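\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\JL}{\mathrm{JL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\tS}{\widetilde S}

\begin{document}

\title[Representations with a symplectic model]{The irreducible representations of $\GL_{2n}(k)$ and $\GL_n(D)$ with a symplectic model}
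\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a $p$-adic field and $D$ the quaternion division algebra over $k$. We determine all irreducible smooth representations of $\GL_{2n}(k)$ distinguished by $\Sp_{2n}(k)$, and all those of $\GL_n(D)$ distinguished by $\Sp_n(D)$. In both cases the answer is the same Hall-type inequality on the Zelevinsky multisegment. It follows that the Jacquet--Langlands transfer, conjugated by the Zelevinsky involution, is a bijection between the two sets of distinguished representations. We also prove that the Langlands multisegment of a distinguished representation of $\GL_{2n}(k)$ is of Speh type, as predicted by Mitra, Offen and Sayag.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a non-Archimedean local field of characteristic zero and $D$ the quaternion division algebra over $k$. A smooth complex representation of $\GL_{2n}(k)$, or of $\GL_n(D)$, is called \emph{distinguished} if it carries a non-zero linear form invariant under $\Sp_{2n}(k)$, or under $\Sp_n(D)$. One also says that it has a symplectic model. The basic problem is to list the irreducible representations with this property.

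For $\GL_{2n}(k)$ the problem goes back to Heumos and Rallis \cite{HR}, who proved that the model is unique. Offen and Sayag \cite{OS1,OS2} solved it for unitary representations, Mitra \cite{Mi} for $\GL_4$ and $\GL_6$, and Mitra, Offen and Sayag \cite{MOS} for ladder representations. The last paper also shows that the Zelevinsky segments of any distinguished representation have even length. Shtotland \cite{Sht} has described the Iwahori part of the problem by equivariant $K$-theory.

For $\GL_n(D)$, Verma \cite{V1} proved uniqueness, treated $n=2$, and recorded conjectures of Prasad. The discrete series were settled in \cite{MSSS,Ma} and the tempered representations in \cite{V2}. Small ranks, ladders and Zelevinsky modules are studied in \cite{SV1,SV2,Sh1}.

In this paper we solve the problem for all irreducible representations of both groups. To state the answer, let $\rho$ be a supercuspidal representation of a general linear group over $k$ or $D$, and let $\nu$ be the absolute value of the determinant or reduced norm. Put $s=2$ if we are over $D$ and the Jacquet--Langlands transfer $\JL(\rho)$ is not supercuspidal, and $s=1$ otherwise. We write segments in half-open form:
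\[
[a,b)_\rho=\{\nu^a\rho,\nu^{a+s}\rho,\dots,\nu^{b-s}\rho\},\qquad a,b\in\mathbb Z,\quad a<b,\quad s\mid b-a .
\]
Every irreducible representation is a product $Z(\m_1)\times\dots\times Z(\m_t)$ of representations attached by the Zelevinsky classification to multisegments on distinct lines $\nu^{\mathbb Z}\rho$.

Order the segments on a line by $[a,b)<[a',b')$ if $a<a'$ and $b<b'$. A sub-multisegment $C$ of $\m$ is \emph{convex} if it contains, with its full multiplicity, every segment of $\m$ lying strictly between two members of $C$. The \emph{width} $\omega(C)$ is the largest number of members of $C$, counted with multiplicity, no two of which are related by $<$.

\begin{definition}
A multisegment $\m$ on a line is \emph{even} if $a\equiv b \pmod 2$ for all $[a,b)\in\m$. It is \emph{balanced} if it is even and, for every integer $t$ and every convex $C\subset\m$ whose members all satisfy $a\le t\le b$,
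\begin{equation}\label{bal}
|C^+|-|C^-|\le\omega(C).
\end{equation}
Here $C^+$ consists of the members with $a\equiv t\pmod 2$, and $C^-$ of the others.
\end{definition}

\begin{theorem}\label{main}
An irreducible representation $Z(\m_1)\times\dots\times Z(\m_t)$ of $\GL_{2n}(k)$ or $\GL_n(D)$, with the $\m_i$ on distinct lines, is distinguished if and only if every $\m_i$ is balanced.
\end{theorem}

Verma observed that the usual Jacquet--Langlands transfer does not preserve distinction \cite[Remark 4.4]{V1}. There is a transfer which does. For $\rho$ over $D$, write the cuspidal support of $\JL(\rho)$ as $\{\sigma,\dots,\nu^{s-1}\sigma\}$. Let $\JL^Z$ be the map on irreducible representations which replaces each $[a,b)_\rho$ in the Zelevinsky multisegment by $[a,b)_\sigma$. This is the usual transfer conjugated by the Zelevinsky involution.

\begin{theorem}\label{transfer}
The map $\JL^Z$ is a bijection from the distinguished irreducible representations of $\GL_n(D)$ onto those of $\GL_{2n}(k)$.
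\end{theorem}

The next statement was obtained in \cite{MOS} under a combinatorial hypothesis, further cases of which are proved in \cite{Sh2}. Our proof does not use that hypothesis.

\begin{theorem}\label{speh}
The Langlands multisegment of a distinguished irreducible representation of $\GL_{2n}(k)$ has the form $\n+\nu\n$.
\end{theorem}

Mackey theory gives the necessity in Theorem \ref{main}. The main difficulty is the converse: one has to show that an invariant form on a standard module factors through its irreducible quotient. We identify the form with explicit cohomology classes on a quiver flag variety. When $\m$ is balanced, these classes are supported on a hypersurface in general position, and a vanishing cycle argument places them in the socle.

The paper is organized as follows. Section 2 fixes notation. Section 3 proves the necessity and Theorem \ref{speh}. Section 4 turns \eqref{bal} into a statement of linear algebra. Section 5 computes the symplectic period in terms of Hecke algebras. Section 6 completes the proofs of Theorems \ref{main} and \ref{transfer}, and Section 7 gives examples.

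\section{Notation and Definitions}

Let $G_n$ be $\GL_n(k)$ or $\GL_n(D)$. Let $X_n$ be the space of non-degenerate alternating forms on $k^n$, or of non-degenerate Hermitian forms on $D^n$. It is empty or a single $G_n$-orbit. Put $\cS_n=C_c^\infty(X_n)$. The involution defining the symplectic group takes an irreducible representation to its contragredient (for $D$ see \cite[Theorem 3.1]{V1}). So an irreducible representation is distinguished exactly when it is a quotient of $\cS_n$. Induction and Jacquet functors are normalized.

Fix a supercuspidal representation $\rho$ of $G_d$. A \emph{word} of a representation is a sequence of integers $(w_1,\dots,w_\ell)$ such that $\nu^{w_1}\rho\otimes\dots\otimes\nu^{w_\ell}\rho$ is a subquotient of its Jacquet module. For $\Delta=[a,b)$, the representation $Z(\Delta)$ has the single word $(a,a+s,\dots,b-s)$, and the essentially square-integrable representation $\delta(\Delta)$ has the reversed word. Their Jacquet modules are obtained by cutting these words.

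Let $\m=\Delta_1+\dots+\Delta_r$, with $\Delta_i=[a_i,b_i)$. The numbering is \emph{standard} if $\Delta_j<\Delta_i$ implies $j>i$. In that case $Z(\m)$ is the unique irreducible subrepresentation of $\zeta(\m)=Z(\Delta_1)\times\dots\times Z(\Delta_r)$; see \cite{Ze,MS}. We write $\Delta_j\prec\Delta_i$ if $\Delta_j<\Delta_i$ and $a_i\le b_j$.

Let $V=\bigoplus V_i$ be the graded complex vector space in which $V_i$ has one basis vector in each of the degrees $a_i,a_i+s,\dots,b_i-s$. Let $N$ be the operator of degree $s$ that sends each basis vector of $V_i$ to the next, and the last to $0$. For even $\m$, we write $(Y,A)$ for the same construction with step $2$ in place of $s$. We write $\Hom_h$ for the linear maps of degree $h$. Two elementary facts will be used.

First, the $N$-linear maps $V_i\to V_j$ of degree $-s$ form a line if $\Delta_j\prec\Delta_i$ and $a_i\equiv a_j\pmod s$, and vanish otherwise. Likewise, for $h=1,2$, the $A$-linear maps $Y_i\to Y_j$ of degree $-h$ form a line if $\Delta_j\prec\Delta_i$ and $a_i-a_j\equiv h\pmod2$, and vanish otherwise. Each line has a generator that sends basis vectors to basis vectors whenever the degrees allow. Second, under the trace pairing, the annihilator of the centralizer of $N$ is the image of $[N,\cdot\,]$, and similarly for $A$.

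We recall two theorems.

\begin{theorem}[\cite{HR,V1,MSSS,Ma}]\label{ds}
An irreducible representation has at most one invariant form up to scalars. The representation $\delta(\Delta)$ is distinguished if and only if $s=2$ and $\Delta$ has one element.
\end{theorem}

\begin{theorem}[\cite{MW,BR}]\label{mw}
The Langlands multisegment of $Z(\m)$ is the graded Jordan type of a generic endomorphism of $V$ of degree $-s$ commuting with $N$.
\end{theorem}

A \emph{matching} in a finite poset $C$ is a set of relations $q<p$ with distinct lower ends and distinct upper ends. By Dilworth's theorem, the largest size of a matching is $|C|-\omega(C)$.

\section{Orbits and Mackey theory}

In this section we prove the necessary conditions. We begin with the geometric lemma. Let $\mathcal T_e$ be $C_c^\infty(G_e)$, with the translation action of $G_e\times G_e$ twisted by the involution $g\mapsto{}^t\bar g^{-1}$ and by a character, so that
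\[
\Hom(\mathcal T_e,\pi\otimes\pi')=\Hom(\nu^{-1}\pi',\pi)
\]
for $\pi$ of finite length and $\pi'$ irreducible.

\begin{lemma}[\cite{Of,MOS,SV2}]\label{geom}
The Jacquet module of $\cS_n$ for a composition $(n_1,\dots,n_r)$ has a finite filtration. Its pieces $\mathcal J$ are indexed by the symmetric matrices $(n_{ij})$ of non-negative integers with row sums $n_i$. The piece $\mathcal J$ is parabolically induced from
$\mathcal U=\bigotimes_i\cS_{n_{ii}}\otimes\bigotimes_{i<j}\mathcal T_{n_{ij}}$, and
\[
\Hom(\mathcal J,\pi_1\otimes\dots\otimes\pi_r)=\Hom\Big(\mathcal U,\ \bigotimes_i r_{(n_{i1},\dots,n_{ir})}(\pi_i)\Big)
\]
for $\pi_i$ of finite length. Here $\mathcal T_{n_{ij}}$ occupies the blocks $(i,j)$ and $(j,i)$, in this order. The diagonal matrix gives the subrepresentation $\cS_{n_1}\otimes\dots\otimes\cS_{n_r}$.
\end{lemma}

The references state this for invariant forms on induced representations. We have taken contragredients, which reverses the blocks in each row and inverts $\nu$. We call $\cS_{n_1}\otimes\dots\otimes\cS_{n_r}$ the \emph{open piece}. It comes from the forms which are non-degenerate on each member of the flag, so its formation is transitive.

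Suppose the $\pi_i$ are irreducible and lie on distinct lines. Then only the open piece can map to $\bigotimes\pi_i$. Hence if $\pi_1\times\dots\times\pi_r$ is distinguished, so is each $\pi_i$. The converse is the hereditary property of symplectic models \cite{Of,MOS,SV2}. From now on we therefore work on the single line $\nu^{\mathbb Z}\rho$.

\begin{lemma}\label{open}
Let $\cS_n\to Z(\m)$ be non-zero. For any standard numbering, the resulting map from the Jacquet module of $\cS_n$ to $\bigotimes Z(\Delta_i)$ is non-zero on the open piece. Moreover $\m$ is even, and $Z(C)$ is distinguished for every convex $C\subset\m$.
\end{lemma}

\begin{proof}
The first assertion follows the argument of \cite[\S7]{MOS}. Suppose a non-diagonal matrix contributes. Let $i$ be the first row with a non-zero off-diagonal entry, and let $j>i$ be the last column with $n_{ij}\ne0$. The block $(i,j)$ is a final part $[c,b_i)$ of $\Delta_i$. The block $(j,i)$ is an initial part of $\Delta_j$, and it equals $[c+1,b_i+1)$. Thus $\Delta_i<\Delta_j$, contrary to the numbering.

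In particular each $Z(\Delta_i)$ is distinguished. If $s=1$, then $\rho$ is not distinguished. Lemma \ref{geom} for $(d,\dots,d)$ then splits $\Delta_i$ into pairs, so $\m$ is even. For $s=2$ evenness is automatic.

Let $C$ be convex. Let $\m'$ consist of the members outside $C$ that exceed some member of $C$, and put $\m''=\m-\m'-C$. There is a standard numbering listing $\m'$, then $C$, then $\m''$. So $Z(\m)\subset Z(\m')\times Z(C)\times Z(\m'')\subset\zeta(\m)$. By the first assertion and transitivity, the open piece for these three blocks maps non-trivially to $Z(\m')\otimes Z(C)\otimes Z(\m'')$.
\end{proof}

\begin{proposition}\label{nec}
If $Z(\m)$ is distinguished, then $\m$ is balanced.
\end{proposition}

\begin{proof}
Take $t$ and $C$ as in \eqref{bal}. By Lemma \ref{open}, $Z(C)$ is distinguished. Let $\mu$ be the number of its Langlands segments containing both exponents $t$ and $t-s$. By Theorem \ref{mw}, $\mu$ is the rank of a generic commuting operator from degree $t$ to degree $t-s$. The matrix of this map has one independent entry for each relation in $C$ if $s=1$, and for each relation in $C^+$ if $s=2$. Its other entries vanish. Hence
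\[
\mu=|C|-\omega(C)\quad(s=1),\qquad \mu=|C^+|-\omega(C^+)\quad(s=2).
\]
In both cases it suffices to show that $\mu\le(2/s)|C^-|$.

Embed $Z(C)$ in the product of the $\delta(\Delta)$ over its Langlands segments, and choose a contributing matrix in Lemma \ref{geom}. Call a letter in a block $(i,j)$ \emph{opening} if $i<j$ and \emph{closing} if $i>j$. The opening letters $a$ are in bijection with the closing letters $a+1$. The decreasing word of each $\delta(\Delta)$ consists of closing letters, then the diagonal block, then opening letters. By Theorem \ref{ds} the diagonal block has at most $s-1$ letters. So in each of our $\mu$ segments, either $t$ is closing or $t-s$ is opening.

If $s=2$, these letters are paired with distinct letters $t-1$, and there are $|C^-|$ of those. If $s=1$, we get $\mu\le2o(t-1)$, where $o(a)$ is the number of opening letters $a$. The sum $o(a)+o(a-1)$ is the multiplicity of $a$ in the cuspidal support. This determines $o$, and gives $o(t-1)=|C^-|$.
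\end{proof}

\begin{proof}[Proof of Theorem \ref{speh}]
Let $\lambda(\mathfrak l)$ be the product of the $\delta(\Delta)$, $\Delta\in\mathfrak l$, in order of increasing ends. Its socle has Langlands multisegment $\mathfrak l$. We show by induction on $n$ that $\Hom(\cS_n,\lambda(\mathfrak l))\ne0$ implies $\mathfrak l=\n+\nu\n$.

Write $\mathfrak l=\mathfrak l_2+\mathfrak l_1+\mathfrak l_0$, where $\mathfrak l_0$ consists of the segments $[a,b)$ with the largest end $b$, and $\mathfrak l_1$ of those with end $b-1$. The representation $\pi_0=\lambda(\mathfrak l_0)$ is irreducible and generic. Apply Lemma \ref{geom} to $\lambda(\mathfrak l_2+\mathfrak l_1)\otimes\pi_0$.

If a matrix with $n_{22}>0$ contributes, a Jacquet module of $\pi_0$ contains an irreducible $\pi'\otimes\pi''$, with $\pi''$ a subquotient of $\cS_{n_{22}}$. By second adjointness $\pi_0$ is a quotient of $\pi''\times\pi'$, so $\pi''$ is generic. This is impossible, since $X_{n_{22}}$ carries no non-zero Whittaker-equivariant distribution \cite{HR,OS2}. Thus $n_{22}=0$, and $\cS_{n_{11}}\otimes\nu^{-1}\pi_0$ maps non-trivially to a Jacquet module of $\lambda(\mathfrak l_2+\mathfrak l_1)$.

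By the usual geometric lemma, the segments of $\mathfrak l_2+\mathfrak l_1$ can be cut into upper parts $\Delta'$ and lower parts $\Delta''$ so that $\cS_{n_{11}}$ maps non-trivially to $\prod\delta(\Delta')$ and $\nu^{-1}\pi_0$ embeds in $\prod\delta(\Delta'')$. Every word of $\nu^{-1}\pi_0$ begins with $b-2$, a letter absent from $\mathfrak l_2$. Hence $\Delta''$ is empty for $\Delta\in\mathfrak l_2$. So $\prod\delta(\Delta')=\lambda(\mathfrak l_2+\mathfrak l_1')$, where the segments of $\mathfrak l_1'$ have end $b-1$. A multisegment with a common end is determined by its support, so $\mathfrak l_1=\mathfrak l_1'+\nu^{-1}\mathfrak l_0$. The induction hypothesis for $\mathfrak l_2+\mathfrak l_1'$ completes the proof.
\end{proof}

\section{Balanced multisegments and square roots}

The aim of this section is to express the balance condition by linear algebra. The result is suggested by the duality between symplectic and Shalika periods in \cite{BZSV}, and it resembles the rigidity conditions of \cite{LM}. Neither work is used in the proofs.

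Let $\m$ be balanced. Write $Y=Y^0\oplus Y^1$ according to the parity of the degree. Let $K$ be the space of $A$-linear endomorphisms of $Y$ of degree $-1$. An element $B\in K$ has components $B_0:Y^0\to Y^1$ and $B_1:Y^1\to Y^0$. Let $K^\epsilon$ be the space of $A$-linear endomorphisms of $Y^\epsilon$ of degree $-2$.

\begin{lemma}\label{hall}
Let $B\in K$ be generic and $c\in K^0$. There are $A$-linear maps $\beta:\ker B_0\to Y^1$ and $\beta':Y^1\to\operatorname{coker}B_1$ of degree $-1$ such that $B_1\beta=c$ on $\ker B_0$, and $\beta'B_0\equiv c$ modulo $\operatorname{im}B_1$.
\end{lemma}

\begin{proof}
The dual of $Y$ is attached to the reflected multisegment, which is again balanced. So it is enough to construct $\beta$. The module $\ker B_0$ is a direct sum of graded cyclic $\C[A]$-modules. Let $y$ generate one of them, with degree $t$ and annihilator $(A^g)$. For $h=0,1,2$, let $U_h$ be the kernel of $A^g$ in degree $t-h$. We must show that $cy\in BU_1$.

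The space $U_h$ has a basis indexed by the set $I_h$ of members $[a,b)$ of $\m$ with
\[
a\equiv t-h\pmod 2,\qquad a\le t-h<b\le t-h+2g.
\]
The matrices of $B:U_0\to U_1$ and $B:U_1\to U_2$ have independent generic entries where the target segment is less than the source segment, and zeros elsewhere. Suppose $cy\notin BU_1$. Choose $y^*\in U_2^*$ that kills $BU_1$ but not $cy$. Then there are $p\in I_0$ in the support of $y$ and $q\in I_2$ in the support of $y^*$ with $q<p$.

Let $P\ni p$ be a minimal dependent set of columns of the first matrix. By Hall's theorem, exactly $|P|-1$ members $j$ of $I_1$ lie below some member of $P$, and they can be matched with distinct elements $p(j)>j$ of $P-\{p\}$. Similarly, let $Q\ni q$ be a minimal dependent set of rows of the second matrix. The members $j$ of $I_1$ lying above some member of $Q$ can be matched with distinct elements $q(j)<j$ of $Q-\{q\}$.

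Let $C$ be the set of members $j$ of $\m$ with $q'\le j\le p'$ for some $q'\in Q$ and $p'\in P$. (Different copies of a segment count as incomparable.) It is convex, and its members satisfy $a\le t\le b$. Each $j\in C^-$ lies in $I_1$, strictly between a member of $Q$ and a member of $P$. The relations $q(j)<j$ and $j<p(j)$ for $j\in C^-$, together with $q<p$, form a matching in $C$. Thus $|C|-\omega(C)\ge2|C^-|+1$, contradicting \eqref{bal}.
\end{proof}

\begin{proposition}\label{factor}
For generic $B\in K$,
\[
K^0=\{B_1b_0+b_1B_0: b\in K\},\qquad K^1=\{B_0b_1+b_0B_1: b\in K\}.
\]
\end{proposition}

\begin{proof}
We use induction on the number of segments. Let $\Delta_i$ be maximal. After a shift we may assume that $a_i$ is even. No element of $K$ has a non-zero component into $Y_i$. So the second equality is the same for $\m$ as for the balanced multisegment $\m-\Delta_i$, and it holds by induction. We deduce the first from it.

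Let $c\in K^0$, and take $\beta,\beta'$ from Lemma \ref{hall}. Extend $\beta$ to a graded linear map $b_0:Y^0\to Y^1$, and lift $\beta'$ to a graded linear map $b_1:Y^1\to Y^0$. Then $c-B_1b_0-b_1B_0$ kills $\ker B_0$ and has image in $\operatorname{im}B_1$. It therefore equals $B_1gB_0$ for some $g$ of degree $0$. Replacing $b_0$ by $b_0+gB_0$, we get $c=B_1b_0+b_1B_0$. It remains to make $b_0$ and $b_1$ commute with $A$.

We have $B_1[A,b_0]+[A,b_1]B_0=0$. As $\beta$ is $A$-linear, $[A,b_0]$ kills $\ker B_0$, so it equals $a'B_0$ with $a'\in\Hom_2(Y^1,Y^1)$. As $\beta'$ is $A$-linear, $[A,b_1]+B_1a'$ has image in $\operatorname{im}B_1$. It also kills $\operatorname{im}B_0$, so it equals $-B_1a''$ with $a''B_0=0$. For $a=a'+a''$ we obtain
\[
[A,b_0]=aB_0,\qquad [A,b_1]=-B_1a .
\]
It follows that $\tr\big(a(B_0b_1'+b_0'B_1)\big)=0$ for all $b'\in K$. By the second equality $a$ annihilates $K^1$, so $a=[A,g']$ for some $g'$ of degree $0$. Now $b_0-g'B_0$ and $b_1+B_1g'$ commute with $A$ and still represent $c$.
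\end{proof}

Call $c\in K^\epsilon$ \emph{non-degenerate} if $(A,c)$ is not a limit of commuting pairs $(A',c')$ of degrees $(2,-2)$ on $Y^\epsilon$ with $A'$ not conjugate to $A$ by a graded automorphism. There are finitely many orbits of $A'$. The commuting pairs over an orbit form its conormal bundle, and these bundles are irreducible of the same dimension. So the non-degenerate elements form a dense open cone in $K^\epsilon$.

\begin{corollary}\label{root}
There is $B\in K$ such that $B_1B_0$ and $B_0B_1$ are both non-degenerate.
\end{corollary}

\begin{proof}
By Proposition \ref{factor}, the maps $B\mapsto B_1B_0$ and $B\mapsto B_0B_1$ have generically surjective differentials. Hence each is dominant.
\end{proof}

\section{Hecke algebra theory}

In this section we find a formula for the symplectic period on a generic deformation of $\zeta(\m)$. It is an algebraic counterpart of the functional equations for open intertwining periods used in \cite{MSSS}.

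\subsection{The module attached to $\cS_n$}
Fix the cuspidal support of an even multisegment, with $\ell$ letters, and put $n=\ell d$. Let
\[
\cP=\bigoplus_w\C[[x_1,\dots,x_\ell]]\,e(w),
\]
where $w$ runs over the orderings of the letters and the $e(w)$ are orthogonal idempotents. The group $S_\ell$ permutes variables and letters simultaneously. Let $f^h$ be the image of $f$ under the transposition $(h,h+1)$, and let $\mathcal Z=\cP^{S_\ell}$. The completed quiver Hecke algebra $R$ is the algebra of operators on $\cP$ generated by $\cP$ and the $\tau_h$, where
\begin{equation}\label{tau}
e(w)\tau_hf=\begin{cases}
e(w)(f-f^h)/(x_h-x_{h+1})& w_{h+1}=w_h,\\
e(w)(x_{h+1}-x_h)f^h& w_{h+1}=w_h+s,\\
e(w)f^h&\text{otherwise.}\end{cases}
\end{equation}
As a right $\cP$-module, $R$ has a basis of reduced monomials in the $\tau_h$, indexed by $S_\ell$.

\begin{theorem}[\cite{BuK,SS,He}; \cite{BK,Ro}]\label{hecke}
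There is a real number $\mathsf q>1$ with the following properties. The Bernstein block of $G_n$ containing $\rho\times\dots\times\rho$ is equivalent to the category of modules over the affine Hecke algebra of $\GL_\ell$ with parameter $\mathsf q^s$. Jacquet functors correspond to restriction to parabolic subalgebras, and the Bernstein generator $\mathsf X_h$ has eigenvalue $\mathsf q^{w_h}$ on the word $w$. The completion of this algebra at the given cuspidal support is $R$, compatibly with parabolic subalgebras, with $\mathsf X_he(w)=\mathsf q^{w_h}(1+x_h)e(w)$.
\end{theorem}

Let $M$ be the $R$-module obtained by completing the component of $\cS_n$ in this block. Its simple quotients are the distinguished irreducible representations with the given support.

Apply Lemma \ref{geom} to $(d,\dots,d)$. Only $d$ times a permutation matrix can contribute to the cuspidal block. The component of $\mathcal T_d$ is $\C[\mathsf X_1^{\pm1},\mathsf X_2^{\pm1}]/(\mathsf X_2-\mathsf q\mathsf X_1)$. The component of $\cS_d$ is finitely generated over $\C[\mathsf X^{\pm1}]$ by \cite{AAG}. By Theorem \ref{ds} all its fibres have dimension $s-1$, so it is free of rank $s-1$.

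Define a \emph{pairing} of $w$ to be a set of disjoint pairs of positions $h<l$ with $w_l=w_h+1$, required to cover all positions if $s=1$. We conclude that $M$ is finitely generated, and that $e(w)M$ has a filtration with one quotient
\begin{equation}\label{filt}
\C[[x_1,\dots,x_\ell]]/(x_h-x_l:\ \{h,l\}\text{ a pair})
\end{equation}
for each pairing of $w$.

A \emph{brick} is a segment $[a,a+2)$. It has $\kappa=2/s$ letters. Our support is a sum of $m=\ell/\kappa$ bricks in exactly one way. For an ordering $\alpha=(\alpha_1,\dots,\alpha_m)$ of their starting points, let $w(\alpha)$ be the concatenation of their words. The open piece for $(\kappa d,\dots,\kappa d)$ gives a $\cP$-submodule $M_\alpha\subset e(w(\alpha))M$. It is the piece \eqref{filt} for the pairing into bricks if $s=1$, and for the empty pairing if $s=2$. We fix a generator for each single brick, and use their tensor product as a generator of $M_\alpha$.

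\begin{lemma}\label{gen}
The $M_\alpha$ generate $M$.
\end{lemma}

\begin{proof}
Otherwise some simple quotient $M\to Z(\m)$ kills all the $M_\alpha$. By Lemma \ref{open}, $\m$ is even and the open piece $\bigotimes\cS_{n_i}$ maps onto $\bigotimes Z(\Delta_i)$. The word of each $Z(\Delta_i)$ has only one pairing. Hence $M_\alpha$ has non-zero image when $w(\alpha)$ is the concatenation of these words.
\end{proof}

\subsection{A formula for the period}
A \emph{shuffle} of $\m$ is a total ordering $F$ of the disjoint union of its segments which is increasing on each segment. Give the segments distinct parameters in the maximal ideal of a power series ring with fraction field $\mathbb K$. Let $x_h(F)$ be the parameter of the $h$-th element of $F$, and let $\cF(\m)$ be the space of $\mathbb K$-valued functions on shuffles.

The formulas \eqref{tau} make $\cF(\m)$ an $R$-module. Indeed, $\cP\otimes_{\mathcal Z}\mathbb K$ is the space of functions on all total orderings. If interchanging the places $h,h+1$ of a shuffle $F$ does not give a shuffle, then the coefficient $x_{h+1}-x_h$ in \eqref{tau} vanishes at $F$. So $\cF(\m)$ is a quotient of $\cP\otimes_{\mathcal Z}\mathbb K$. It is absolutely simple over $R\otimes_{\mathcal Z}\mathbb K$, because $\cP$ separates the shuffles and the $\tau_h$ connect them. We write $\delta_F$ for the characteristic function of $F$.

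Let $\m$ be even, and cut its segments into bricks. A shuffle is \emph{unbroken of type $\alpha$} if it is a concatenation of these bricks with starting points $\alpha$. In that case let $z_h(F)$ be the parameter of the $h$-th brick, and put
\begin{equation}\label{phi}
\varphi_\alpha(F)=\prod_{h<l,\ \alpha_l=\alpha_h+1}\big(z_h(F)-z_l(F)\big)^{\kappa}.
\end{equation}
Put $\varphi_\alpha(F)=0$ for all other shuffles.

\begin{proposition}\label{formula}
There is an $R$-linear map $M\to\cF(\m)$ which takes $M_\alpha$ onto $\cP\varphi_\alpha$ for every $\alpha$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Suppose first that $\m$ is the sum $\mathfrak b$ of the bricks, with independent variables as parameters. The module $M_{\mathbb K}=M\otimes_{\mathcal Z}\mathbb K$ is the sum of its $\cP$-eigenspaces, indexed by total orderings $F$. By \eqref{filt}, the eigenspace of $F$ has dimension at most one, and is zero unless $F$ is a shuffle. If $F$ is unbroken of type $\alpha$, every piece \eqref{filt} other than $M_\alpha$ vanishes after localizing at $F$. The eigenspace is then a line spanned by the image of $M_\alpha$.

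This line and $\mathbb K\delta_F$ are the same one-dimensional module over the parabolic subalgebra of the bricks. The induced module has dimension $\ell!/\kappa^m=\dim\cF(\mathfrak b)$, and it maps non-trivially to both $\cF(\mathfrak b)$ and $M_{\mathbb K}$. Hence $M_{\mathbb K}\simeq\cF(\mathfrak b)$. The generator of $M_\alpha$ goes to a function whose support is exactly the set of unbroken shuffles of type $\alpha$. Denote its values by $\psi(F)$.

Let $F'$ be obtained from an unbroken $F$ by exchanging two adjacent bricks, with starting points $a,b$ and parameters $z,z'$ in this order. By transitivity of open pieces, the module $M$ for these two bricks maps to the functions on shuffles that agree with $F$ elsewhere. Such a map is unique up to a scalar. So $\gamma_{ab}(z,z')=\psi(F')/\psi(F)$ can be computed with $m=2$.

\emph{Step 2.} Let $m=2$ and $\Lambda=\C[[z,z']]$. We claim that
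\begin{equation}\label{cob}
\gamma_{ab}(z,z')=g_{ba}(z',z)/g_{ab}(z,z'),
\end{equation}
where $g_{ab}$ is a unit of $\Lambda$ if $b\ne a+1$, and a unit times $(z-z')^\kappa$ if $b=a+1$. We may assume $b\ge a$.

Suppose $b=a$. The word $w(a,a)$ has one pairing, so its word space is $M_{(a,a)}$. The operator $\tau_1$ (if $s=2$) or $\tau_2\tau_1\tau_3\tau_2$ (if $s=1$) preserves this space. By \eqref{tau} it takes $\psi$ to the constant function $(\psi(F)-\psi(F'))/(z-z')$. Hence $\gamma_{aa}\in1+(z-z')\Lambda$. Since $\gamma_{aa}(z,z')\gamma_{aa}(z',z)=1$, we can take $g_{aa}=(1+\gamma_{aa})^{-1}$.

Suppose $b\ge a+2$. Both $w(a,b)$ and $w(b,a)$ have one pairing. A monomial in the $\tau_h$ takes $\delta_F$ to $\delta_{F'}$, so $\psi(F)\in\Lambda\psi(F')$. There is only one balanced multisegment with this support; for $b=a+2$ it is $[a,a+4)$. Its representation has the word $w(a,b)$. By Proposition \ref{nec}, $M$ is therefore generated by $M_{(a,b)}$. The letters are distinct, so \eqref{tau} involves no denominators, and $\psi(F')\in\Lambda\psi(F)$. Thus $\gamma_{ab}$ is a unit.

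Suppose $b=a+1$ and $s=2$. The word space of $(b,a)$ is $M_{(b,a)}$, and $\tau_1$ maps it isomorphically onto the word space of $(a,b)$. By \eqref{filt}, the quotient of the latter by $M_{(a,b)}$ is $\Lambda/(z-z')$. So $\psi(F)/\psi(F')$ is a unit times $z-z'$.

Suppose $b=a+1$ and $s=1$. Take $a=0$, and mark the letters of the second brick by primes. Then $F=011'2'$ and $F'=1'2'01$. Put $F''=01'12'$. The only even multisegment with this support is $[0,2)+[1,3)$. Its representation has the word $1201$, which has one pairing. So $M_{(1,0)}$ generates $M$. Normalize $\psi(F')=1$. Two permutations take $1201$ to $0112$, and \eqref{tau} gives
\[
\tau_3\tau_1\tau_2\,\delta_{F'}=(z-z')^2\delta_{F''},\qquad
\tau_2\tau_3\tau_1\tau_2\,\delta_{F'}=-(z-z')(\delta_F+\delta_{F''}).
\]
These two functions span the image of $e(0112)M$ over $\Lambda$. The functions in their span that vanish at $F''$ form $\Lambda(z-z')^2\delta_F$. By \eqref{filt}, the quotient $e(0112)M/M_{(0,1)}$ is $\C[[x_1,\dots,x_4]]/(x_1-x_3,x_2-x_4)$. Evaluation at $F''$ is non-zero on this quotient, hence injective. So $M_{(0,1)}$ has image $\Lambda(z-z')^2\delta_F$. This proves \eqref{cob}.

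\emph{Step 3.} For any $m$, it follows from \eqref{cob} that $\psi(F)$ is a constant times $\prod_{h<l}g_{\alpha_h\alpha_l}(z_h(F),z_l(F))$. Dividing by the constant proves the proposition for $\mathfrak b$.

For general $\m$, specialize the variable of each brick to the parameter of its segment. The denominators in \eqref{tau} involve only bricks with a common letter, and such bricks lie in different segments. So the functions whose values are regular at this specialization form an $R$-submodule of $\cF(\mathfrak b)$. By Lemma \ref{gen} it contains the image of $M$. Specializing, and then restricting to the shuffles of $\m$, gives the required map.
\end{proof}

\section{Existence of symplectic models}

In this section $\m$ is balanced, with a standard numbering. We realize the functions $\varphi_\alpha$ as equivariant cohomology classes, and show that their non-equivariant limits lie in $Z(\m)$.

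\subsection{Quiver flag varieties}
Let $E=\Hom_s(V,V)$. The group of graded automorphisms of $V$, with Lie algebra $\g$, has finitely many orbits on $E$. Let $T=\C^\times$ act on $V_i$ with weight $-i$. Choose a $T$-stable complement $\fs$ to $[\g,N]$ in $E$, and put $S=N+\fs$. By Section 2 the weights of $\fs$ are positive. So $T$ contracts $S$ to $N$. It follows that $S$ is transversal to every orbit and meets the orbit of $N$ only at $N$.

Let $\widetilde E$ be the variety of pairs $(e,F)$, where $e\in E$ and $F$ is an $e$-stable complete flag $V=F_0\supset\dots\supset F_\ell=0$ of graded subspaces. Its components are indexed by the words $w$, where $w_h$ is the degree of $F_{h-1}/F_h$. The preimage $\tS$ of $S$ is smooth, and it is proper over $S$. Its $T$-fixed points are the shuffles of $\m$. By the Bia\l ynicki-Birula decomposition, $H_T^*(\tS)$ is free over $H_T^*(\mathrm{pt})=\C[u]$. Put $\mathcal H=H^*_T(\tS)\otimes_{\C[u]}\C[[u]]$.

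We recall the following from \cite{VV} and \cite[\S8.6]{CG}. Let $\cL$ be the direct image on $E$ of the constant sheaf on $\widetilde E$. The completed equivariant Ext-algebra of $\cL$ is $R$. Here $x_h$ is the Chern class of $F_{h-1}/F_h$, and $\tau_h$ is convolution with the variety of pairs of stable flags that differ only in $F_h$. Moreover $\cL=\bigoplus_OL_O\otimes\mathrm{IC}(O)$, the sum being over the orbits, and the graded spaces $L_O$ are the simple $R$-modules.

By the localization formula, these convolutions act on restrictions to the fixed points by \eqref{tau}. So $\mathcal H$ is an $R$-submodule of $\cF(\m)$, where $\Delta_i$ has parameter $-iu$. By contraction,
\[
\mathcal H/u\mathcal H=H^*(\tS)=H^*(\cL_N)=\bigoplus_OL_O\otimes H^*(\mathrm{IC}(O)_N).
\]
Shift degrees so that the $\mathrm{IC}(O)|_S$ are perverse. Their stalks at $N$ lie in negative degrees, except for the orbit $O_N$ of $N$, which contributes $L_{O_N}$ in degree $0$. The algebra $R$ does not lower this degree, so $L_{O_N}$ is a submodule.

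This submodule is $Z(\m)$. Indeed, counting shuffles shows that $H^*(\tS)$ and $\zeta(\m)$ have the same words with multiplicity, hence the same composition factors. So $Z(\m)=L_O$ for an orbit $O$ whose closure contains $N$. By descending induction on orbits, each $O\ne O_N$ of this kind already corresponds to its own multisegment.

Call $e\in S$ \emph{critical} for a function $f$ on $S$ if it is a critical point of the restriction of $f$ to $S\cap O_e$, where $O_e$ is the orbit of $e$.

\begin{lemma}\label{van}
Let $\Sigma\subset S$ be a closed subvariety containing $N$, and let $f$ be a regular function on $S$ vanishing on $\Sigma$. Assume that no point of $\Sigma-\{N\}$ near $N$ is critical for $f$. Then every class in $H^*(\tS)$ which vanishes over $S-\Sigma$ lies in the submodule $Z(\m)$.
\end{lemma}

\begin{proof}
Such a class comes from the cohomology of $\cL|_S$ with supports in $\Sigma$. So it suffices to show that $(R\Gamma_\Sigma\cK)_N\to\cK_N$ is zero on cohomology, for $\cK=\mathrm{IC}(O)|_S$ with $O\ne O_N$. The complex of vanishing cycles
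\[
\Phi=(R\Gamma_{\{\operatorname{Re}f\ge0\}}\cK)|_{f^{-1}(0)}
\]
is perverse and is supported on the critical points \cite[\S\S8.6, 10.3]{KS}. Since $\Sigma\subset f^{-1}(0)$, our map factors through $(R\Gamma_\Sigma\Phi)_N$. Near $N$, the support of $\Phi$ meets $\Sigma$ at most in $N$. So $(R\Gamma_\Sigma\Phi)_N$ is the costalk of $\Phi$ at $N$, which lies in degrees $\ge0$. The stalk $\cK_N$ lies in degrees $<0$.
\end{proof}

To check the hypothesis we use the following consequence of the transversality $E=\fs+[\g,e]$.

\medskip\noindent $(*)$ \emph{Suppose $df_N=\tr(\xi\,\cdot)$ on $\fs$, where $\xi$ has degree $-s$ and commutes with $N$. For each critical $e$ there is a unique $\eta$ of degree $-s$ with $[e,\eta]=0$ and $df_e=\tr(\eta\,\cdot)$ on $\fs$. As $e\to N$, we have $\eta\to\xi$.}
\medskip

Indeed, $\eta$ exists because $df_e$ kills $\fs\cap[\g,e]$. Uniqueness and convergence hold because the linear map $\eta\mapsto([e,\eta],\tr(\eta\,\cdot)|_\fs)$ is injective for every $e\in S$, and depends continuously on $e$.

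\subsection{The period classes}

\begin{proposition}\label{classes}
There are a constant $c\in\C((u))^\times$ and classes $v_\alpha\in H_T^*(\tS)$ such that:
\begin{enumerate}
\item $v_\alpha=\pm c\,\varphi_\alpha$ in $\cF(\m)$, with a sign depending only on $\alpha$;
\item some $v_\alpha$ has non-zero image in $H^*(\tS)$;
\item the image of every $v_\alpha$ in $H^*(\tS)$ lies in $Z(\m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $B$ as in Corollary \ref{root}. Let $F^\circ$ be the shuffle which lists $\Delta_1,\dots,\Delta_r$ in turn, and let $\alpha^\circ$ be its type. For (2) we will show that $v_{\alpha^\circ}$ is a non-zero class of degree $0$.

\medskip\emph{The case $s=1$.} We have $V=Y\oplus NY$, with $N^2=A$ on $Y$. For $A'\in\Hom_2(Y,Y)$ put
\[
N(A')=\begin{pmatrix}0&A'\\1&0\end{pmatrix},\qquad \iota=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \xi=\begin{pmatrix}B&0\\0&B\end{pmatrix}.
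\]
Let $S_A$ be a slice for $(Y,A)$, constructed in the same way as $S$, and let $\Sigma=N(S_A)$. Both $E$ and $[\g,N]$ are sums of their diagonal and off-diagonal parts. The directions of $\Sigma$ give a complement to $[\g,N]$ in the off-diagonal part. So we may choose $\fs$ stable under conjugation by $\iota$, with $\Sigma\subset S$.

An $A'$-stable flag $(F_h)$ of $Y$ with word $\alpha$ gives an $N(A')$-stable flag of $V$ with word $w(\alpha)$. Its members are the spaces $F_h\oplus NF_h$ and $F_{h+1}\oplus NF_h$. As $A'$ runs over $S_A$, we obtain a smooth closed $T$-stable subvariety $W_\alpha\subset\tS$. Let $v_\alpha$ be its class.

The fixed points of $W_\alpha$ are the unbroken shuffles of type $\alpha$. At such a point $v_\alpha$ is the ratio of the Euler classes of the tangent spaces of $\tS$ and $W_\alpha$. In the representation ring of $T$,
\begin{equation}\label{tan}
T_F\tS=\g/\g_F+E_F-E/\fs,
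\end{equation}
where the subscript $F$ denotes the maps preserving $F$. The last term does not depend on $F$. The non-zero weights of the first two are $\pm(x_h-x_l)$, one for each pair of positions $h<l$ from different segments with $w_l-w_h\in\{0,1\}$. The same holds for $W_\alpha$, with bricks in place of letters and $\{0,2\}$ in place of $\{0,1\}$.

Consider two bricks from different segments, occurring in the order $a,b$, with parameters $z,z'$. They contribute a power of $z-z'$ to the ratio, with a sign depending only on $a,b$. The exponent is $1,2,3$ for $b-a=-1,0,1$, and is $0$ otherwise. The exponents $1,2,1$ give a product independent of $F$, up to a sign depending on $\alpha$. What remains is \eqref{phi} with $\kappa=2$. This proves (1).

Since the numbering is standard, $\fs\simeq\bigoplus_{i<j}\mathrm{Ext}^1_N(V_j,V_i)$, where $\mathrm{Ext}^1_N$ is the cokernel of $[N,\cdot\,]:\Hom_0\to\Hom_1$. By \eqref{tan}, the dimension of $\tS$ at $F^\circ$ is then the sum over $i<j$ of the dimensions of the spaces of $N$-linear maps $V_j\to V_i$ of degree $0$. For $W_{\alpha^\circ}$ we get the same sum for $A$-linear maps $Y_j\to Y_i$. The difference counts $A$-linear maps $Y_j\to Y_i$ of degree $-1$, and there are none for $i<j$. This proves (2).

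For (3), let $f(e)=\tr(\xi e)$. It vanishes on $\Sigma$, and $W_\alpha$ lies over $\Sigma$. Let $e=N(A')\in\Sigma$ be critical, and let $\eta$ be as in $(*)$. Since $\iota e\iota=-e$ and $\iota\xi\iota=\xi$, uniqueness gives $\iota\eta\iota=\eta$. From $[e,\eta]=0$ we get $\eta=\operatorname{diag}(B',B')$ with $[A',B']=0$. As $e\to N$, the commuting pair $(A',B'^2)$ tends to $(A,B^2)$. By non-degeneracy, $A'$ is conjugate to $A$ for $e$ near $N$. Since $A'\in S_A$, this forces $e=N$. So Lemma \ref{van} applies.

\medskip\emph{The case $s=2$.} Now $(V,N)=(Y,A)$. Put
\[
P=\Hom_{-1}(Y^0,Y^1),\qquad P'=\Hom_1(Y^0,Y^1),
\]
and let $\partial_e=[e,\cdot\,]:P\to P'$ for $e\in S$. Let $J=\operatorname{im}\partial_A$. Choose a $T$-equivariant projection $\mathrm{pr}:P'\to J$, and a $T$-stable complement $P^c$ to $\ker\partial_A$. The map $\mathrm{pr}\circ\partial_e:P^c\to J$ is invertible at $A$, hence on all of $S$ by contraction. On the part of $\tS$ with word $\alpha$, consider the complex of equivariant vector bundles
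\[
P_F\longrightarrow P\oplus P'_F\longrightarrow J,\qquad b\mapsto(b,\partial_eb),\quad (b,a)\mapsto\mathrm{pr}(\partial_eb-a).
\]
The first map is injective on fibres and the second is surjective. Let $\mathcal E_\alpha$ be the middle cohomology bundle, and let $v_\alpha$ be its Euler class.

At a fixed point, $\mathcal E_\alpha=P/P_F+P'_F-J$, and none of these spaces has weight zero. The weights of $P/P_F$ are $\pm(z_h-z_l)$ for $h<l$ with $\alpha_l=\alpha_h+1$ and $\alpha_h$ odd. Those of $P'_F$ are the same with $\alpha_h$ even. This proves (1), with $c^{-1}$ the Euler class of $J$.

At $F=F^\circ$, the space $P_F$ contains $\ker\partial_A$. The map $\partial_A:P_F\to P'_F$ is surjective, because its cokernel is dual to a space of $A$-linear maps $Y_j\to Y_i$ of degree $-1$ with $i<j$. So $\mathcal E_{\alpha^\circ}$ has rank $0$, which proves (2).

For (3), let $B_0(e)$ be the unique element of $B_0+P^c$ with $\mathrm{pr}\,\partial_eB_0(e)=0$. Put
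\[
f(e)=\tr\big(B_1\,\partial_eB_0(e)\big),\qquad\Sigma=f^{-1}(0).
\]
The pair $(B_0(e),0)$ defines a section of $\mathcal E_\alpha$. Where it vanishes we have $\partial_eB_0(e)=0$, and so $f(e)=0$. Hence the non-equivariant Euler class vanishes over $S-\Sigma$. Since $B_1$ commutes with $A$, we have $df_A=\tr(\xi\,\cdot)$ with $\xi=B_0B_1-B_1B_0$. Both components of $\xi$ are non-degenerate. By $(*)$, a critical point near $A$ is conjugate to $A$, hence equal to $A$. So Lemma \ref{van} applies again.
\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem \ref{main}]
The reduction to one line and the necessity were proved in Section 3. Let $\m$ be balanced, and multiply the map $M\to\cF(\m)$ of Proposition \ref{formula} by $c$. By Lemma \ref{gen} and Proposition \ref{classes}(1), its image is generated by the $v_\alpha$, so it lies in $\mathcal H$. Reduction modulo $u$ gives a map $M\to H^*(\tS)$. By Proposition \ref{classes}(2) and (3), its image is $Z(\m)$. Thus $Z(\m)$ is a quotient of $\cS_n$.
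\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
The map $\rho\mapsto\sigma$ is a bijection between the supercuspidal representations of all general linear groups over $D$ and those over $k$. It commutes with twisting by $\nu$, and $s=2$ exactly when $\sigma$ has odd degree (see \cite[\S4]{MSSS}). So $\JL^Z$ is injective, and its image contains every representation whose multisegments are even. It does not change the pairs $(a,b)$, so it preserves and reflects the balance condition. Now apply Theorem \ref{main}.
\end{proof}

\section{Explicit examples}

In this section we compare the criterion with earlier results.

\medskip\noindent (1) Let $\m$ be an even ladder, that is, a chain for $<$. Its convex subsets are intervals, of width at most $1$. So $\m$ is balanced exactly when consecutive segments $\Delta'\prec\Delta$ have starting points of opposite parity. For $\GL_{2n}(k)$ this is the ladder criterion of \cite{MOS}.

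\medskip\noindent (2) Let $\m=\sum_ad_a[a,a+2)$. Then $\m$ is balanced if and only if
\[
d_a\ge\min(d_{a-1},d_{a+1})\quad\text{for all }a.
\]
When $s=2$, this family contains all tempered representations on the line. For these, with $\rho$ unitary, we have $d_a=d_{-a}$, and $d_a\ge d_{a+2}$ for $a\ge0$. The condition becomes $d_0\ge d_1\ge d_2\ge\cdots$, which is the classification of \cite{V2}.

\medskip\noindent (3) Evenness and Speh type together do not imply distinction. Let $\rho$ be the trivial character of $k^\times$, and let
\[
\m=[0,2)+[2,4)+[1,5)+[2,6).
\]
The algorithm of \cite{MW} shows that the representation $Z(\m)$ of $\GL_{12}(k)$ has Langlands multisegment $\n+\nu\n$, where $\n=[0,3)+[2,3)+[3,5)$. However, $C=[0,2)+[2,4)$ is convex and violates \eqref{bal} for $t=2$. So $Z(\m)$ is not distinguished.

\end{document}
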